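\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Betti numbers of covers]{Power savings for the Betti numbers of Galois covers of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_0$ be a projective manifold of dimension $n$, and let $X\to X_0$ be an \'etale Galois cover of degree $D$. We denote by $\delta$ the least degree of a curve in $X$, with respect to a fixed polarization of $X_0$. We show that
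$$b_k(X)\leq C\,D\,\delta^{-\frac{n-k}{n}}\qquad (0\leq k\leq n),$$
with a constant $C$ independent of the cover. The number of holomorphic $k$-forms obeys the same bound, with $\delta$ replaced by the least degree of a curve through any one given point. Nothing is assumed about the curvature or the fundamental group of $X_0$. It follows that if $X_0$ has large fundamental group, for instance if it is aspherical, then outside the middle degree the normalized Betti numbers $b_k(X)/D$ decay polynomially in the systole of $X$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X_0$ be a connected complex projective manifold of dimension $n\geq 2$, and let $H$ be an ample line bundle on it. By a \emph{cover} we mean a connected finite \'etale Galois cover $\pi:X\to X_0$. Its degree is denoted by $D$, and the inverse image of $H$ is still denoted by $H$. For $x\in X$ we put
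$$\delta(X,x):=\min\{H\cdot Z:\ Z\subset X \hbox{ is an irreducible curve through } x\},$$
and we put $\delta(X):=\min_x\delta(X,x)$.

By lifting a triangulation of $X_0$ one gets
\begin{equation}\label{trivial}
b_k(X)\leq C\,D.
\end{equation}
The problem studied here is to decide when, and by how much, this can be improved for $k\neq n$. Some hypothesis is necessary: the bound is attained for $k=2$ if $X_0$ is the blow-up of a point on another manifold, and for $k=1$ if $X_0$ is ruled over a curve of genus at least two. In both examples $\delta(X)$ remains bounded. On the other hand, $\delta(X)$ is unbounded when the algebraic fundamental group of $X_0$ is large in the sense of J.~Koll\'ar, cf.\ \cite{Kol95}, \cite{DD14}.

\smallskip

Along a tower of covers, $b_k(X)/D$ converges to an $L^2$ Betti number \cite{Luc94}. The Singer conjecture predicts that the limit vanishes for $k\neq n$ if $X_0$ is aspherical and the tower exhausts the universal cover. This was proved by M.~Gromov for K\"ahler hyperbolic manifolds \cite{Gro91}, and in \cite{JZ00}, \cite{CX01} in nonpositive curvature. For linear fundamental groups, Y.~Deng and B.~Wang obtained the expected sign of the Euler characteristic and the vanishing of $L^2$ holomorphic forms \cite{DW24a}, \cite{DW24b}.

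The \emph{speed} of the convergence is a separate problem, for which we refer to \cite{Luc16}. Even when the limit is known to be zero, the general estimate of B.~Clair and K.~Whyte \cite{CW03} only gains the logarithm of the systole. To gain a power of it, they need the positivity of a Novikov--Shubin invariant. The other rates we know of rely on a special structure: negative curvature \cite{DS20}, a $p$-adic analytic tower \cite{BLLS14}, or covers induced from the Albanese variety \cite{DL19}. For congruence covers of arithmetic ball quotients, the conjecture of P.~Sarnak and X.~Xue \cite{SX91} predicts $b_k(X)=O(D^{k/n+\varepsilon})$; see \cite{MS19} for stronger bounds derived from the endoscopic classification.

\medskip

\noindent Our first result shows that curves of small degree are the only obstruction to an improvement of \eqref{trivial}, and it gives a rate which depends on the dimension alone.

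\begin{theo}\label{betti}
There is a constant $C=C(X_0,H)$ such that for every cover $X\to X_0$ of degree $D$ and every $0\leq k\leq n$ we have
\begin{equation}
b_k(X)\leq C\,D\,\delta(X)^{-\frac{n-k}{n}}.
\end{equation}
\end{theo}

\noindent One always has $\delta(X)=O(D)$. When $\delta(X)$ is comparable to $D$, the bound reads $b_k(X)=O(D^{k/n})$, which is the exponent of Sarnak and Xue.

The second result is the birational counterpart of the first. Let $T^k(X)\subset H^k(X,\Q)$ be the smallest rational sub-Hodge structure whose complexification contains $H^{k,0}(X)$.

\begin{theo}\label{forms}
There is a constant $C=C(X_0,H)$ such that for every cover $X\to X_0$ of degree $D$, every point $x\in X$ and every $0\leq k\leq n$ we have
\begin{equation}
h^0(X,\Omega_X^k)\leq \dim T^k(X)\leq C\,D\,\delta(X,x)^{-\frac{n-k}{n}}.
\end{equation}
\end{theo}

We say that $\pi_1(X_0)$ is \emph{large} if the universal cover of $X_0$ contains no compact analytic subset of positive dimension; this holds when $X_0$ is aspherical. We say that it is \emph{generically large} if some point of the universal cover lies on no irreducible subset of this kind. We fix a K\"ahler metric in $c_1(H)$ on $X_0$, and we denote by $\sys(X)$ the length of the shortest non-contractible loop in $X$. We then obtain a polynomial rate, with no spectral hypothesis.

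\begin{cor}\label{systole}
Let $0\leq k\leq n$. If $\pi_1(X_0)$ is large, then every cover satisfies
$$b_k(X)\leq C\,D\,\sys(X)^{-\frac{n-k}{n}},$$
with $C$ independent of the cover. If $\pi_1(X_0)$ is generically large, the same bound holds for $\dim T^k(X)$.
\end{cor}

\medskip

The model for the proof is the classical argument of Castelnuovo, Severi and Weil on the square of a curve, where the Hodge index theorem bounds the K\"unneth component in $H^1\otimes H^1$ of a correspondence. Here we use a product $B\times X$, where $B\subset X$ is a linear section of dimension $k$. The primitive cohomology of degree $k$ gives a class $\Xi$ on this product, whose square and whose integral on the diagonal are both of the size of the Betti number to be estimated. We blow up the diagonal and compare these two quantities by means of the Hodge--Riemann relations. The saving comes from the fact that the exceptional divisor can be given a weight of order $\delta^{1/n}$, while the polarization of the factor $X$ stays fixed.

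Section 2 contains the construction of the required linear system. The tools are borrowed from Diophantine approximation and from the theory of Seshadri constants: the unbalanced divisors of P.~Vojta \cite{Voj89}, the chain argument in the product theorem of G.~Faltings \cite{Fal91}, and the differentiation method of L.~Ein, O.~K\"uchle and R.~Lazarsfeld \cite{EKL95}. The Hodge theoretic argument is carried out in Section 3. Its main point is a pointwise inequality for a harmonic $(1,1)$-form, whose integral is an intersection number. Theorem \ref{forms} and Corollary \ref{systole} are proved in Section 4.

\section{Volumes and base loci along the diagonal}

Replacing $H$ by a multiple only changes the constants in our statements. Let $\cD^1(H)$ be the sheaf of differential operators of order at most one on $H$. The Leibniz rule identifies it with $\cD^1(H^{e})$ for every $e\geq 1$. We can therefore assume from now on that, on $X_0$,
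\begin{equation}\label{normal}
H \hbox{ is very ample and } \cD^1(H)\otimes H \hbox{ is generated by global sections.}
\end{equation}
We fix a cover $X\to X_0$ with group $\Gamma$. We denote by $d$ the degree $H^n$ computed on $X_0$, and by $v=Dd$ the degree computed on $X$. Degrees of subvarieties are taken with respect to $H$.

Condition \eqref{normal} has two consequences on $X$. First, for every $e\geq 1$ there are global operators $H^e\to H^{e+1}$ of order at most one which locally generate all such operators. Hence their $q$-fold compositions locally generate the operators of order at most $q$. Second, $T_X\otimes H$ is globally generated. So the restriction of $S^\nu\Omega^1_X$ to any irreducible subvariety is a subsheaf of a direct sum of copies of $H^\nu$.

The second fact will be combined with the following remark. If $\mathcal F$ is a subsheaf of rank $\rho$ of a direct sum of copies of a line bundle $A$ on an irreducible projective variety, then
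\begin{equation}\label{rank}
h^0(\mathcal F)\leq \rho\, h^0(A).
\end{equation}
Indeed, the projection of $\mathcal F$ to $\rho$ suitable summands is injective.

\smallskip

Every irreducible subvariety $V\ni x$ of positive dimension satisfies
\begin{equation}\label{degree}
\deg V\geq \delta(X,x),
\end{equation}
as one sees by cutting $V$ with inverse images of general hyperplanes through $\pi(x)$. In particular $v\geq\delta(X,x)$. Moreover, the properness of Chow varieties shows that for every $\delta$ the set
$$\Sigma_\delta:=\{x\in X:\ \delta(X,x)<\delta\}$$
is Zariski closed.

\medskip

\noindent We will need two known results. The first one concerns Seshadri constants.

\begin{theo}[{\cite[Theorem 3.1]{EKL95}}]\label{ekl}
Let $A$ be a nef line bundle on an irreducible projective variety, and let $\alpha>0$. Assume that $A^j\cdot V\geq (j\alpha)^j$ for every irreducible subvariety $V$ of dimension $j\geq 1$ which is not contained in a given countable union of proper closed subvarieties. Then $\varepsilon(A,x)\geq\alpha$ for very general $x$.
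\end{theo}

\noindent By \eqref{degree}, it follows that for $\delta\geq 1$
\begin{equation}\label{sesh}
\Sigma_\delta\neq X\quad\Longrightarrow\quad \varepsilon(H,x)\geq \frac{\delta^{1/n}}{n}\ \hbox{ for very general } x\in X.
\end{equation}
The second result is a form of Fujita's approximation theorem.

\begin{theo}[{\cite[Theorem 11.4.11]{Laz04}}]\label{fujita}
Let $N$ be a big divisor on a projective manifold of dimension $l$. Let $(pN)^{[l]}$ be the number of points, outside the base locus, in the intersection of $l$ general members of $|pN|$. Then $\vol(N)=\limsup_p p^{-l}(pN)^{[l]}$.
\end{theo}

\noindent The number $(pN)^{[l]}$ is also the top self-intersection of the free part of $|pN|$ on a resolution of this linear system.

\medskip

Let $H_1,H_2$ be the inverse images of $H$ on $X\times X$. Let $\Delta$ be the diagonal, and let $E$ be the exceptional divisor of its blow-up. For positive integers $a,b,\mu$ we put
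$$N(a,b,\mu):=aH_1+bH_2-\mu E.$$
We identify the sections of $pN(a,b,\mu)$ with the sections $s(x,y)$ of $p(aH_1+bH_2)$ which vanish to order at least $p\mu$ along $\Delta$.

\begin{lem}\label{volumes}
Let $N=N(a,b,\mu)$.
\begin{enumerate}
\item[{\rm (i)}] We have $\vol(N)\geq \binom{2n}{n}\,v\,\big(a^nb^nv-\mu^n(a+b+\mu)^n\big)$.
\smallskip

\item[{\rm (ii)}] Let $x\in X$ be very general, let $y\neq x$, and let $\mu'\geq 0$ be an integer such that $\varepsilon(H,x)$ and $\varepsilon(H,y)$ are at least $\mu+\mu'$. Assume that for every $p$ and every section $s$ of $pN$, the section $s(x,\cdot)$ vanishes to order at least $p\mu'$ at $y$. Then
$$\vol(N)\leq \binom{2n}{n}\,v\,a^n\big(b^nv-\mu^n-\mu'^n\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) We filter the sections of $p(aH_1+bH_2)$ by their order along $\Delta$. The leading forms of order $\nu$ are sections of $S^\nu\Omega^1_X\otimes H^{p(a+b)}$; let $\rho_\nu$ be the rank of the subsheaf they generate. By \eqref{rank},
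\begin{equation}\label{count}
h^0(pN)\geq h^0(X,H^{pa})\,h^0(X,H^{pb})-\Big(\sum_{\nu<p\mu}\rho_\nu\Big)\,h^0\big(X,H^{p(a+b+\mu)}\big).
\end{equation}
Since $\rho_\nu\leq\binom{\nu+n-1}{n-1}$, the sum is at most $(p\mu)^n/n!+O(p^{n-1})$, and (i) follows.

(ii) Put $U:=H^0(X,H^{pb})$. The sections of $pN$ are sections of the bundle $U\otimes H^{pa}$ on the first factor. As $x$ is very general, the rank of the subsheaf they generate is, for every $p$, the dimension of the span of the $s(x,\cdot)$. These are sections of $p(bH-\mu E_x-\mu'E_y)$ on the blow-up of $X$ at $x$ and $y$. The hypothesis on the Seshadri constants makes this divisor nef. So the rank is at most $(b^nv-\mu^n-\mu'^n)p^n/n!+O(p^{n-1})$, and we conclude by \eqref{rank}.
\end{proof}

\noindent The next statement is the geometric input for both theorems.

\begin{prop}\label{base}
There are integers $A\geq n+2$ and $C_0\geq 1$, depending only on $n$, with the following property. Let $m\geq 1$ be an integer and let $\delta\geq C_0\,d\,m^n$. Let $\bB\subset X\times X$ be the image of the stable base locus of $N(Am,n+1,m)$.
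\begin{enumerate}
\item[{\rm (i)}] If $\Sigma_\delta\neq X$, then $\bB$ does not dominate the first factor.
\item[{\rm (ii)}] If $\Sigma_\delta=\emptyset$, then $\dim\bB<n$.
\end{enumerate}
\end{prop}

\begin{proof}
We fix $A\geq n+2$ such that
\begin{equation}\label{choiceA}
\Big(1+\frac{3n+2}{A-n}\Big)^n<1+\frac{1}{(2n+1)^n}.
\end{equation}
For $0\leq i\leq n$ we put
$$a_i:=(A-i)m,\qquad b_i:=n+1-i,\qquad \mu_i:=(2i+1)m,\qquad N_i:=N(a_i,b_i,\mu_i).$$
Thus $N_0$ is the divisor of the statement, and $(b_i+\mu_i)/a_i\leq (3n+2)/(A-n)$. In both cases $\Sigma_\delta\neq X$, so $v\geq\delta$. If $C_0$ is large enough, all the $N_i$ are big by Lemma \ref{volumes}(i), and \eqref{sesh} gives $\varepsilon(H,x)\geq(2n+2)m$ for very general $x$.

Let $S_i\subsetneq X\times X$ be the common zero set of the sections of all the multiples of $N_i$. It is invariant under the diagonal action of $\Gamma$. Let $s$ be a section of $pN_{i+1}$. If we apply to $s$ a composition of $pm$ of our global operators in the first variable and of $p$ of them in the second, we obtain a section of $pN_i$, because $\mu_{i+1}-m-1\geq\mu_i$. Therefore, in local coordinates and trivializations,
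\begin{equation}\label{deriv}
\partial_x^\alpha\partial_y^\beta s=0\ \hbox{ on } S_i\qquad\hbox{whenever } |\alpha|\leq pm,\ |\beta|\leq p.
\end{equation}
In particular $S_i\subset S_{i+1}$.

We first examine the base locus away from $E$. Suppose that $S_0$ has an irreducible component $Z_0\neq\Delta$ of dimension at least $n$, which in case (i) dominates the first factor. We choose components $Z_i$ of $S_i$ with $Z_0\subset Z_1\subset\dots\subset Z_n$. Their dimensions lie between $n$ and $2n-1$, so $Z_i=Z_{i+1}=:Z$ for some $i$. Thus $Z$ is a component of $S_{i+1}$, it is not contained in $\Delta$, and \eqref{deriv} holds on it. We write $a,b,\mu,N$ for $a_{i+1},b_{i+1},\mu_{i+1},N_{i+1}$, and we distinguish two cases.

\medskip

\noindent $\bullet$ \emph{The variety $Z$ dominates both factors.} At a general point $(x,y)$ of $Z$, the tangent space of $X\times\{y\}$ surjects onto the normal space of $Z$. Hence \eqref{deriv} implies that every section of $pN$ vanishes to order at least $pm$ along $Z$. We can apply Lemma \ref{volumes}(ii) at a very general point of $Z$, with $\mu'=m$. Comparing with Lemma \ref{volumes}(i), we get
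$$\mu^n+m^n\leq \mu^n\Big(1+\frac{b+\mu}{a}\Big)^n.$$
As $\mu\leq(2n+1)m$, this contradicts \eqref{choiceA}.

\medskip

\noindent $\bullet$ \emph{One of the two projections, say $f$, is not dominant on $Z$.} In case (i), $f$ is the second projection. Put $W:=f(Z)$ and $w:=\dim W$. The general fibre of $Z\to W$ has dimension $j=\dim Z-w\geq 1$. Its degree is at least $\delta$ by \eqref{degree}: in case (i) it is not contained in $\Sigma_\delta$, since $Z$ dominates the first factor, and in case (ii) the set $\Sigma_\delta$ is empty. Let $(u_1,u_2)$ be $(w,j)$ if $f$ is the first projection and $(j,w)$ if it is the second. We have
\begin{equation}\label{degZ}
H_1^{u_1}\cdot H_2^{u_2}\cdot Z\geq\delta\deg W.
\end{equation}

Let $p$ be divisible enough, so that the ideal $\mathfrak b\subset\cO_{X\times X}$ generated by the sections of $pN$ has zero set $S_{i+1}$. Through a general point of $Z$ we can find a germ $U_1\times U_2$, with $U_1,U_2$ smooth of dimensions $n-u_1,n-u_2$, which is transverse to $Z$: one factor is taken transverse to $W$, and the other one transverse to the fibre. The scheme defined by $\mathfrak b$ is Cohen--Macaulay at a general point of $Z$, so its length along $Z$ is the colength of the restriction of $\mathfrak b$ to this germ. By \eqref{deriv}, the restriction is contained in $\mathfrak m_{U_1}^{pm+1}+\mathfrak m_{U_2}^{p+1}$. It follows that
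\begin{equation}\label{lengthZ}
\length\big(\cO_{X\times X,Z}/\mathfrak b\big)\geq \frac{(pm)^{n-u_1}\,p^{n-u_2}}{(n!)^2}.
\end{equation}

We now use B\'ezout's theorem in the form of St\"uckrad and Vogel \cite{Vog84}. Put $L:=aH_1+bH_2$, and let $D_1,\dots,D_{2n}\in|pL|$ be the divisors of general sections of $pN$. Starting from $\gamma_0=[X\times X]$, we write $\gamma_{l-1}\cdot D_l=\gamma_l+\gamma'_l$, where $\gamma'_l$ collects the components contained in $S_{i+1}$. All these intersections are proper and all these cycles are effective. Taking degrees, we obtain
$$(pL)^{2n}=(pN)^{[2n]}+\sum_l (pL)^{2n-l}\cdot\gamma'_l.$$
Let $c$ be the codimension of $Z$. As $Z$ is a component of $S_{i+1}$, it occurs in $\gamma'_c$ with multiplicity equal to the length of $D_1\cap\dots\cap D_c$ along $Z$, and this is at least the length \eqref{lengthZ}. The same holds for every translate of $Z$ under $\Gamma$. The distinct translates of $W$ are the components of $\pi^{-1}(\pi(W))$, so their degrees add up to at least $D$. Using \eqref{degZ}, \eqref{lengthZ} and $a\geq m$, we infer that
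$$(pL)^{2n}-(pN)^{[2n]}\geq \frac{p^{2n}\,m^n\,\delta\, D}{(n!)^2}.$$
Theorem \ref{fujita} and Lemma \ref{volumes}(i) now give
$$\frac{m^n\,\delta\, D}{(n!)^2}\leq L^{2n}-\vol(N)\leq\binom{2n}{n}\,\mu^n(a+b+\mu)^n\,D\,d.$$
The right hand side is at most $m^{2n}Dd$ times a constant depending only on $n$. This is impossible if $C_0$ is large enough.

\medskip

So $Z_0$ does not exist. To obtain (i) and (ii), it remains to show that the intersection of $E$ with the stable base locus of $N_0$ does not dominate $X$. Suppose that it does. Then at every point $x\in X$ there is a tangent direction $\ell_x$ at which all the sections of all the $pN_0$ vanish.

Put $a:=a_0-m$ and $b:=b_0$. Let $s$ be a section of $p(aH_1+bH_2)$ of order $\nu$ along $\Delta$, where $pm\leq\nu<2pm$. Its leading form at $x$ is a homogeneous polynomial $P$ of degree $\nu$ on $T_{X,x}$. We apply $\nu-pm$ operators in the first variable to $s$, and we multiply the result by a section of $(2pm-\nu)H_1$ which does not vanish over $x$. This gives a section of $pN_0$. Up to a non-zero factor, its term of degree $pm$ at $x$ is the derivative of $P$ along the symbols of these operators. Thus all the derivatives of $P$ of order $\nu-pm$ vanish at $\ell_x$, and by Euler's formula so do those of lower order. With the notation of \eqref{count}, this shows that
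$$\rho_\nu\leq\binom{\nu+n-1}{n-1}-\binom{\nu-pm+n-1}{n-1}\qquad(pm\leq \nu<2pm).$$
Hence \eqref{count} yields
$$\vol N(a,b,2m)\geq\binom{2n}{n}\,v\,\Big(a^nb^nv-\big((2m)^n-m^n\big)(a+b+2m)^n\Big).$$
Comparing with Lemma \ref{volumes}(ii) for $\mu=2m$ and $\mu'=0$, we obtain
$$1\leq(1-2^{-n})\Big(1+\frac{b+2m}{a}\Big)^n,$$
which again contradicts \eqref{choiceA}.
\end{proof}

\section{Proof of Theorem \ref{betti}}

The proof is divided into six steps. In this section the constants implied by the symbols $\lesssim$ and $O(\cdot)$ depend only on $n$.

\medskip

\noindent\textbf{Step 1.} Put $\delta:=\delta(X)$. Let $t\geq 1$ be an integer depending only on $n$, whose value will be fixed in Step 6; the implied constants in Steps 2 to 5 are independent of it. Let $m$ be the largest integer such that
\begin{equation}\label{choicem}
\max(C_0,2^nt)\,d\,m^n\leq\delta.
\end{equation}
If $m=0$, then $\delta$ is bounded in terms of $n$ and $d$, and the theorem follows from \eqref{trivial}. The case $k=n$ is also contained in \eqref{trivial}. So we assume that $m\geq 1$ and $k<n$.

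Let $T\subset H^k(X,\C)$ be the space of classes which are primitive with respect to $H$, and put $h:=\dim T$. By the Lefschetz decomposition, it is enough to prove for every $k<n$ that
\begin{equation}\label{goal}
h\lesssim v\,m^{k-n}.
\end{equation}
For $k=0$ this follows from $m^n\leq\delta\leq v$. From now on $1\leq k<n$, and we write
$$r:=n-k,\qquad M:=n+k,\qquad a:=Am,\qquad b:=n+1.$$

\medskip

\noindent\textbf{Step 2.} Let $B\subset X$ be the inverse image of the intersection of $r$ general members of $|H|$ on $X_0$. It is a connected manifold of dimension $k$ and degree $v$. We work on the $M$-dimensional manifold $B\times X$, with the ample class $L:=aH_1+bH_2$. Let $\Delta_B$ be the graph of the inclusion of $B$ in $X$.

The blow-up of $B\times X$ along $\Delta_B$ is the inverse image of $B\times X$ in the blow-up of $X\times X$ along $\Delta$. Let $N$ be the restriction of $N(a,b,m)$ to it. The stable base locus of $N$ lies over $\bB\cap(B\times X)$, and since $B$ is general, Proposition \ref{base}(ii) gives
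\begin{equation}\label{small}
\dim \bB\cap(B\times X)<k.
\end{equation}
The conormal bundle of $\Delta_B$ is $\Omega^1_X|_B$. The count of leading forms used in Lemma \ref{volumes}(i) therefore shows that
$$L^M-\vol(N)\leq\binom{M}{n}\,m^n(a+b+m)^k\,v\lesssim m^na^kv.$$
Moreover $N$ is big, being the restriction of a big divisor to a general member of a covering family.

We apply Theorem \ref{fujita} to a sufficiently divisible multiple of $N$, and we resolve the corresponding linear system by blowing up smooth centres over its base locus. We obtain a modification $Y\to B\times X$ and an effective $\Q$-divisor $G'$ on $Y$, such that $L-G'$ is nef and $L^M-(L-G')^M\lesssim m^na^kv$. There is also an effective exceptional $\Q$-divisor $G''$ such that $L-G''$ is ample. We put $G:=(1-\eta)G'+\eta G''$, where $\eta>0$ is rational and small. Then the following properties hold.

\begin{enumerate}
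\item[(a)] Over a non-empty Zariski open subset of $B$, the manifold $Y$ is the blow-up of $\Delta_B$. We now denote by $E$ the closure of the corresponding exceptional divisor.
\smallskip

\item[(b)] We have $G=\tau E+F$, where $m/2\leq\tau\leq 2m$, and where $F$ is effective and lies over $\bB\cap(B\times X)$. In particular no component of $F$ dominates $B$.
\smallskip

\item[(c)] The class $\omega:=L-G$ is ample, and $L^M-\omega^M\lesssim\tau^na^kv$.
\end{enumerate}

\noindent We introduce the notation
$$\theta:=t\,aH_1,\qquad \omega_t:=\omega+\theta,\qquad L_t:=L+\theta,\qquad S:=\tau^n\int_B\theta^k=\tau^nt^ka^kv.$$
Thus $G=L_t-\omega_t$ and $\theta^{k+1}=0$. A general fibre of $Y\to B$ is the blow-up of $X$ at one point, and computing on it gives
\begin{equation}\label{fibre}
G\cdot\theta^k\cdot\omega^{n-1}=S,\qquad G^2\cdot\theta^k\cdot\omega^{n-2}=-S,\qquad \theta^k\cdot\omega^n=\frac{b^nv-\tau^n}{\tau^n}\,S\geq tS.
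\end{equation}
The last inequality holds because $t\tau^n\leq\delta\leq v$, by \eqref{choicem}.

\medskip

\noindent\textbf{Step 3.} We construct next the class $\Xi$. For $\alpha\in T$ of type $(p,q)$ we put $\alpha^*:=i^{p-q}(-1)^{k(k-1)/2}\,\overline\alpha$. By the Hodge--Riemann relations, $T$ has a basis $\alpha_1,\dots,\alpha_h$ of classes of pure type such that
$$\int_B\alpha_j\wedge\alpha_l^*=\int_X\alpha_j\wedge\alpha_l^*\wedge H^r$$
equals $1$ for $j=l$ and $0$ otherwise. We define
$$\Xi:=\sum_{j=1}^h {\rm pr}_1^*(\alpha_j|_B)\wedge{\rm pr}_2^*\,\alpha_j^*\ \in H^{k,k}(B\times X),$$
and we use the same letter for its inverse image on $Y$.

By primitivity, $H_2^{r+1}\cdot\Xi=0$. We also have $H_1\cdot\Xi=0$. Indeed, the Gysin map $H^{k+2}(B)\to H^{2n-k+2}(X)$ is injective by the Lefschetz hyperplane theorem, and it sends $H\cdot\alpha_j|_B$ to $H^{r+1}\cdot\alpha_j=0$. Consequently
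\begin{equation}\label{xi}
L_t^{r+1}\cdot\Xi=0,\qquad \Big|\int_Y\Xi\cdot\overline\Xi\cdot L_t^r\Big|\leq b^rh,\qquad\int_{\Delta_B}\Xi=h.
\end{equation}
The class $\Xi$ has degree $2k$, so \eqref{small} implies that
\begin{equation}\label{vanish}
\Xi \hbox{ pulls back to zero on a resolution of each component of } F.
\end{equation}
The same is true of $\theta^k$, by (b). On the other hand, $E$ maps to $\Delta_B\simeq B$, where both $\Xi$ and $\theta^k$ have top degree. Thus $\Xi-\lambda\theta^k$ pulls back to zero on a resolution of every component of $G$, provided that $\lambda=h/\int_B\theta^k$. By the projection formula,
\begin{equation}\label{key}
G\cdot\Xi=\lambda\,G\cdot\theta^k,\qquad\hbox{where }\lambda=\frac{h\tau^n}{S}.
\end{equation}
For the same reasons of degree, $G\cdot\theta^k\cdot L_t=0$ and $G\cdot\theta^k\cdot\overline\Xi=0$. Now $L_t^j-\omega_t^j=G\cdot\sum_{l<j}\omega_t^{l}L_t^{j-1-l}$, so \eqref{xi} and \eqref{key} give
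\begin{equation}\label{almost}
\omega_t^{r+1}\cdot\Xi=-\lambda\,G\cdot\theta^k\cdot\omega_t^r,\qquad\qquad\Big|\int_Y\Xi\cdot\overline\Xi\cdot\omega_t^r\Big|\lesssim h.
\end{equation}

\medskip

\noindent\textbf{Step 4.} We represent $\omega$ by a K\"ahler form on $Y$, and $\theta$ by the inverse image of a K\"ahler form on $B$, keeping the same letters. We endow $Y$ with the metric $\omega_t=\omega+\theta$ and the volume form $\omega_t^M$. For a cohomology class $\xi$, let $\|\xi\|$ be the $L^2$ norm of its harmonic representative, which is the least $L^2$ norm of a representative. The forms $\theta$ and $\omega$ lie between $0$ and $\omega_t$. Hence multiplication by $\theta$, $\omega$ or $\omega_t$ has operator norm $\lesssim 1$ on cohomology.

\begin{lem}\label{norms}
We have $\|G\|^2\lesssim S$ and $\|G\cdot\omega^{n-1}\|^2\lesssim S/t$.
\end{lem}

\begin{proof}
Let $P$ be a product of $M-1$ classes taken among $aH_1$, $L$ and $\omega$. These classes are nef, so is $L-aH_1$, and $G$ is effective. By (c) we get
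$$0\leq G\cdot P\leq\sum_{l<M}G\cdot L^l\cdot\omega^{M-1-l}=L^M-\omega^M\lesssim \frac{S}{t^k}.$$
Since $G=L-\omega$, we also have $|G^2\cdot P'|\lesssim S/t^k$ for every product $P'$ of $M-2$ such classes. We expand the powers of $\omega_t$ as polynomials in $t$, of degree at most $k$, and we use \eqref{fibre}. This gives
\begin{equation}\label{numbers}
0\leq G\cdot\omega_t^{M-1}\lesssim S,\qquad -G^2\cdot\omega_t^{M-2}=\binom{M-2}{k}S+O\Big(\frac St\Big),\qquad\omega_t^M\geq tS.
\end{equation}

Let $g$ be the harmonic $(1,1)$-form representing $G$. We denote by $\tr g$ and $|g|$ the trace and the Hilbert--Schmidt norm of its matrix in an orthonormal frame. We have pointwise
$$|g|^2\,\omega_t^M=(\tr g)^2\,\omega_t^M-M(M-1)\,g^2\wedge\omega_t^{M-2}.$$
The function $\tr g$ is harmonic, hence equal to the constant $M\,(G\cdot\omega_t^{M-1})/\int_Y\omega_t^M$. By \eqref{numbers}, the integral of its square is $O(S/t)$. Therefore
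\begin{equation}\label{normG}
\int_Y|g|^2\,\omega_t^M=c\,S+O\Big(\frac St\Big),\qquad\hbox{where } c:=\frac{M!}{k!\,(n-2)!}.
\end{equation}
This proves the first assertion.

We define a function $\Phi$ on $Y$ by
$$\Phi\,\omega_t^M:=|g|^2\,\omega_t^M+c\,g^2\wedge\theta^k\wedge\omega^{n-2}.$$
By \eqref{fibre} and \eqref{normG}, the main terms cancel in its integral, and $\int_Y\Phi\,\omega_t^M=O(S/t)$. So the second assertion will follow from the pointwise inequality
\begin{equation}\label{pointwise}
|g\wedge\omega^{n-1}|^2\lesssim\Phi.
\end{equation}

At a given point we choose an $\omega_t$-orthonormal frame in which $\theta$ is diagonal, with eigenvalues $\theta_1,\dots,\theta_k\in[0,1]$ followed by $n$ zeros. We put $\rho:=\theta_1\cdots\theta_k$. Let $g'$ and $\omega'$ be the parts of $g$ and $\omega_t$ which only involve the last $n$ coordinates. Then
$$c\,g^2\wedge\theta^k\wedge\omega^{n-2}=\rho\,\big((\tr g')^2-|g'|^2\big)\,\omega_t^M,$$
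and hence
$$\Phi=(1-\rho)\,|g|^2+\rho\,|g-g'|^2+\rho\,(\tr g')^2.$$
If $\rho\leq 1/2$, then $\Phi\geq|g|^2/2$ and \eqref{pointwise} is clear. Assume that $\rho>1/2$. The non-zero eigenvalues of $\omega-\omega'$ are among the numbers $1-\theta_l$, which lie in $[0,1-\rho]$. Moreover $n\,g'\wedge\omega'^{\,n-1}=(\tr g')\,\omega'^{\,n}$. It follows that
$$|g\wedge\omega^{n-1}|\lesssim(1-\rho)\,|g|+|g-g'|+|\tr g'|,$$
which gives \eqref{pointwise} in this case as well.
\end{proof}

\medskip

\noindent\textbf{Step 5.} We now estimate the norm of $\Xi$; the facts from Hodge theory used here can be found in \cite[Chapter 6]{Voi02}. Since $M-2k=r$, the Lefschetz decomposition for $\omega_t$ reads
$$\Xi=\Xi_0+\omega_t\cdot\zeta,\qquad\omega_t^{r+1}\cdot\Xi_0=0,$$
with $\Xi_0$ of type $(k,k)$ and $\zeta$ of type $(k-1,k-1)$. Multiplication by $\omega_t^{r+2}$ preserves harmonic forms, and it is a pointwise isomorphism from degree $2k-2$ to degree $2M-2k+2$. By \eqref{almost} and Lemma \ref{norms} we obtain
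$$\|\zeta\|^2\lesssim\|\omega_t^{r+2}\cdot\zeta\|^2=\|\omega_t^{r+1}\cdot\Xi\|^2\lesssim\lambda^2\|G\|^2\lesssim\lambda^2S.$$
The class $\Xi_0$ is primitive and of pure type, so the Hodge--Riemann relations give
$$\|\Xi_0\|^2\lesssim\Big|\int_Y\Xi_0\cdot\overline\Xi_0\cdot\omega_t^r\Big|=\Big|\int_Y\Xi\cdot\overline\Xi\cdot\omega_t^r-\int_Y\zeta\cdot\overline\zeta\cdot\omega_t^{r+2}\Big|\lesssim h+\|\zeta\|^2.$$
Altogether,
\begin{equation}\label{normXi}
\|\Xi\|^2\lesssim h+\lambda^2S.
\end{equation}

\medskip

\noindent\textbf{Step 6.} By \eqref{key} and \eqref{fibre} we have
$$\int_Y\Xi\cdot G\cdot\omega^{n-1}=\lambda S.$$
The Cauchy--Schwarz inequality, together with \eqref{normXi} and Lemma \ref{norms}, shows that
$$\lambda^2S^2\leq\frac{C_1}{t}\,\big(hS+\lambda^2S^2\big),$$
where $C_1$ depends only on $n$, and not on $t$. We fix $t\geq 2C_1$. The last term is then absorbed by the left hand side, and we get $h^2\tau^{2n}=\lambda^2S^2\leq hS$. In other words
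$$h\leq\frac{S}{\tau^{2n}}=\frac{t^ka^kv}{\tau^n}\leq 2^n(tA)^k\,v\,m^{k-n}.$$
This is \eqref{goal}, and Theorem \ref{betti} follows.\qed

\begin{rema}\label{used}
Steps 3 to 6 apply to any subspace $T$ of the primitive cohomology which is the sum of its components of pure type. The dimension bound \eqref{small} was only needed to ensure that $\bB\cap(B\times X)$ does not dominate $B$, and to obtain \eqref{vanish}.
\end{rema}

\section{Proof of Theorem \ref{forms}}

\subsection{Transcendental classes}

Let $x\in X$ and put $\delta:=\delta(X,x)$, so that $\Sigma_\delta\neq X$ and $\delta\leq v$. We define $m$ by \eqref{choicem}. As in Step 1 above, we may assume that $m\geq 1$ and $1\leq k<n$, and we have to prove \eqref{goal} for
$$T:=T^k(X)\otimes\C.$$

By the definition of $T^k(X)$, a morphism of rational Hodge structures which vanishes on $H^{k,0}(X)$ vanishes on $T$. This applies to multiplication by $H^{r+1}$, so $T$ consists of primitive classes.

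We check the two conditions of Remark \ref{used}. By Proposition \ref{base}(i), the image of $\bB$ in the first factor is a proper closed subset of $X$, and it does not contain a general $B$. So $\bB\cap(B\times X)$ does not dominate $B$, and the construction of Step 2 goes through.

Next, let $F'$ be a resolution of a component of $F$, and let $f:F'\to B\subset X$ be the map induced by the first projection. Its image has dimension less than $k$, so $f^*$ vanishes on holomorphic $k$-forms. Hence $f^*$ vanishes on $T$. In particular $f^*\alpha_j=0$ for all $j$, which gives \eqref{vanish}. Steps 3 to 6 now yield \eqref{goal}, and Theorem \ref{forms} is proved.\qed

\subsection{Curves and systoles}

We finally prove Corollary \ref{systole}. Let $\widetilde x$ be a point of the universal cover which lies on no compact curve. Let $x$ be its image in $X$, and put $R:=\sys(X)/2$. The covering map sends the open ball of radius $R$ about $\widetilde x$ biholomorphically onto the open ball of radius $R$ about $x$. Therefore no curve through $x$ is contained in the latter ball.

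An irreducible curve $Z\ni x$ is connected, so it contains points at distances $0,1,\dots,\lfloor R\rfloor$ from $x$. The open balls of radius $1/2$ about these points are disjoint. By Lelong's inequality, the area of $Z$ in each of them is at least a constant $c>0$ which depends only on the metric of $X_0$. The total area of $Z$ is $H\cdot Z$, and thus
$$\delta(X,x)\geq\frac c2\,\sys(X).$$
If $\pi_1(X_0)$ is large, this holds for every $x\in X$, and we apply Theorem \ref{betti}. If it is generically large, this holds for one point, and we apply Theorem \ref{forms}.\qed

\section{Further remarks}

Theorem \ref{forms} can be read as an existence statement, in the spirit of the Castelnuovo--de Franchis theorem. If $h^0(X,\Omega^k_X)\geq\eta D$ for some $k<n$ and $\eta>0$, then through \emph{every} point of $X$ there is a curve of degree at most $(C/\eta)^{n/(n-k)}$.

\smallskip

The dependence of the constants on $X_0$ is explicit. Assume that $H$ satisfies \eqref{normal}. The proofs give a constant $C(n)$ such that for $k<n$ and $\delta(X)\geq C(n)\,d$ we have
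\begin{equation}\label{explicit}
\frac{b_k(X)}{D}\leq C(n)\,d\,\Big(\frac{d}{\delta(X)}\Big)^{\frac{n-k}{n}},
\end{equation}
and likewise for $\dim T^k(X)$, with $\delta(X,x)$ in place of $\delta(X)$. Holomorphic Euler characteristics are integers, and they are multiplicative in \'etale covers. So it is enough to make the right hand side of \eqref{explicit} smaller than $1/(2n)$ for a single cover in order to obtain the following criterion, which makes sense even when the fundamental group is finite.

\begin{cor}
There is a constant $C'(n)$ with the following property. Assume that $H$ satisfies \eqref{normal}. If $\delta(X,x)\geq C'(n)\,d^{\,n+1}$ for one point of one cover, then $\chi(X_0,K_{X_0})\geq 0$. If $\delta(X)\geq C'(n)\,d^{\,n+1}$ for one cover, then $(-1)^{n-p}\chi(X_0,\Omega^p_{X_0})\geq 0$ for all $p$.
\end{cor}

\medskip

We do not know whether the exponent $(n-k)/n$ is optimal for $0<k<n$. By \eqref{sesh}, Theorem \ref{forms} would be improved if one could replace $\delta(X,x)^{1/n}$ by the Seshadri constant of $H$ at a very general point. Our argument does not give this. The difficulty lies in the components of the base locus which fail to dominate the second factor, in the proof of Proposition \ref{base}. That is also the only place where the Galois hypothesis was used.

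\end{document}
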